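\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sol}{\mathcal{T}}
\newcommand{\cone}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}

\title{An irrotational fast dynamo on $\mathbb{T}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a flow without vorticity can be a fast dynamo. The velocity field is deterministic and time-periodic, and it is the gradient of a trigonometric polynomial in space and time. For every sufficiently small resistivity $\kappa$, the magnetic growth rate per period equals $\log 2$ up to an error $e^{-c/\kappa}$. The lower bound holds at all times, with a seed field and a prefactor independent of $\kappa$, and the result is stable under smooth perturbations of the velocity that are small in $C^1$. We realize the stretch--twist--fold map by a potential flow in such a way that mean stretching grows no faster than flux. This gives growth for exponentially long times, and Jensen's formula for a Fredholm determinant extends it to all times.
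\end{abstract}

\section{Introduction}

Let $\T^3=(\R/4\Z)^3$; any other side length amounts to rescaling $\kappa$ below. Given a smooth velocity field $u:\R\times\T^3\to\R^3$, not assumed divergence-free, and a resistivity $\kappa>0$, let $B^\kappa$ solve the induction equation
\begin{equation}\label{eq:induction}
\partial_tB^\kappa=\nabla\times(u\times B^\kappa)+\kappa\Delta B^\kappa,\qquad \nabla\cdot B^\kappa=0,\qquad B^\kappa|_{t=0}=B_0.
\end{equation}
The growth rate of $u$ is
\[
\gamma(u,\kappa):=\sup_{B_0\in L^2,\ \nabla\cdot B_0=0}\ \limsup_{t\to\infty}\frac1t\log\|B^\kappa_t\|_{L^2},
\]
and $u$ is a \emph{fast dynamo} if $\liminf_{\kappa\to0}\gamma(u,\kappa)>0$. We prove that this can happen when $\nabla\times u$ vanishes identically.

\begin{theorem}\label{thm:main}
There exist a real trigonometric polynomial $\phi$ on $(\R/\Z)\times\T^3$, a smooth, divergence-free, mean-zero field $B_0$, and constants $c,\kappa_0>0$ such that the following holds for $u=\nabla\phi$. For all $\kappa\in(0,\kappa_0]$ and all $t\ge0$,
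\begin{equation}\label{eq:main lower}
\|B^\kappa_t\|_{L^2}\ge c\exp\Big(\big(\log2-e^{-c/\kappa}\big)t\Big),
\end{equation}
and
\begin{equation}\label{eq:main rate}
|\gamma(u,\kappa)-\log2|\le e^{-c/\kappa}.
\end{equation}
The same is true, with $c$ and $\kappa_0$ depending on $u$, for every smooth $u$ of period $1$ in time that is sufficiently close to $\nabla\phi$ in $C^0_tC^1_x$.
\end{theorem}

\begin{remark}
Time dependence is necessary. If $u=\nabla\phi$ is steady, then \eqref{eq:induction} reads $\partial_tB=-\kappa\nabla\times\big(e^{\phi/\kappa}\nabla\times(e^{-\phi/\kappa}B)\big)$, so $\int e^{-\phi/\kappa}|B|^2$ is nonincreasing. This is the familiar nonnegativity of the Witten Laplacian~\cite{Wit82}.
\end{remark}

\begin{remark}
The time-one map of our flow has an attractor, so a mass density carried by the flow does not stay bounded. The density plays no role in \eqref{eq:induction}, and by Lemma~\ref{lem:smoothing} the field grows at the same rate in $L^1$, so the growth is not an effect of concentration. Still, we do not address whether there is an irrotational fast dynamo with bounded density, such as a superposition of weak sound waves.
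\end{remark}

\subsection{Irrotational dynamos}

Most of the theory of fast dynamos concerns incompressible flows; see~\cite{CG95}. Rigorous incompressible examples on $\T^3$ are recent. They include the Lipschitz flows of Coti Zelati, Sorella and Villringer~\cite{CSV26} and of Niebel~\cite{Nie26}, and the smooth random flow of Rowan~\cite{Row26}. Such examples necessarily have vorticity, since a velocity field on $\T^3$ that is both divergence-free and curl-free is constant in space.

Irrotational flows arise in astrophysics as sound waves and as expansion waves driven by explosions. The evidence on whether they can sustain a magnetic field has pointed both ways. Kazantsev, Ruzmaikin and Sokolov~\cite{KRS85} predicted growth in acoustic turbulence. In the Gaussian white-in-time model, the analysis of Martins Afonso, Mitra and Vincenzi~\cite{MMV19} gives growth of the ensemble-averaged magnetic energy for compressible flows. On the other hand, the simulations of Mee and Brandenburg~\cite{MB06} found no dynamo in purely irrotational turbulence at any accessible magnetic Reynolds number; see also~\cite{EDV23}. The resulting suggestion that such turbulence cannot be a dynamo is discussed in~\cite[Section 6.14]{BN11}.

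To our knowledge, no individual irrotational flow had been proved to be a fast dynamo. Theorem~\ref{thm:main} gives an open set of them among time-periodic potential flows. In particular, there is no antidynamo theorem for this class, even for fast dynamo action.

\subsection{Discussion of the proof}

The mechanism is the stretch--twist--fold cycle of Vainshtein and Zeldovich~\cite{VZ72}, in which a flux tube is wound twice around its original position. A compressible flow can map a whole neighborhood of the tube strictly into itself. The doubling of flux is then a statement about homology and survives small perturbations. Since Lie brackets of gradient fields span all trigonometric vector fields, a potential flow can produce such a map.

The difficulty is resistivity. The solution of \eqref{eq:induction} is an average of frozen-in fields over noisy flows. With probability about $e^{-c/\kappa}$ per period, the noise throws the tube out of the trapping region. If the ejected field were then stretched at a rate above $\log2$, it could overtake and cancel the main term after a time of order $1/\kappa$. We deal with this in two steps.

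First, we control the map on the whole torus, so that the mean stretching after $n$ periods is $O(2^n)$. We do so by composing with a long gradient flow, a device of Smale~\cite{Sma73} and Shub and Sullivan~\cite{SS75}. The flux then keeps doubling up to time $e^{c/\kappa}$.

Second, we show that growth lasting this long cannot be transient. The period operator $\sol$ has trace norm $O(\kappa^{-2})$, and $D(z)=\det(1-z\sol)$ has constant term $1$. Jensen's formula therefore gives
\[
\int_0^1\log|D(se^{2\pi i\varphi})|\,d\varphi\ge0,
\]
whatever the other coefficients may be. This inequality is used in~\cite{Row26}, in a random phase, to rule out cancellation in a Fourier mode of the magnetic field. Here the variable is the spectral parameter, and the inequality limits transients to times polynomial in $1/\kappa$. Playing an exponentially small error against a polynomial bound on the logarithm of a resolvent is familiar from the passage from quasimodes to resonances~\cite{TZ98}.

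\section{Proof of the main result}

We write $\|L\|$ for the operator norm and $e^X$ for the time-one map of a vector field $X$. Constants $c,C>0$ may change from line to line and never depend on $\kappa$ or $n$. A diffeomorphism $F$ acts on magnetic fields by
\[
F_\#B:=\Big(\frac{DF\,B}{\det DF}\Big)\circ F^{-1}.
\]
All our diffeomorphisms preserve orientation, so
\begin{equation}\label{eq:push}
\int a\cdot F_\#B=\int(a\circ F)\cdot DF\,B,\qquad \|F_\#B\|_{L^1}\le\|B\|_{L^\infty}\int\|DF\|.
\end{equation}

\begin{definition}
A diffeomorphism $f$ of $\T^3$ \emph{doubles flux} if there are a $C^1$-open set $\mathcal U\ni f$ of diffeomorphisms, a constant $C_0$, and smooth fields $a,B_0$, with $B_0$ divergence-free and mean-zero, such that every composition $F=f_n\circ\dots\circ f_1$ of $n\ge0$ elements of $\mathcal U$ satisfies
\begin{equation}\label{eq:doubling}
\int a\cdot F_\#B_0=2^n\qquad\text{and}\qquad\int\|DF\|\le C_02^n.
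\end{equation}
\end{definition}

This property is open in $C^1$. We build such a map around the cubical grid. Let $\Gamma\subset\T^3$ be the set of points with at least two integer coordinates, viewed as a graph with edges of length one. Let $\Sigma$ and $\Gamma^*$ be the sets of points with at least one and at least two coordinates in $\frac12+\Z$, respectively. Each component of $\Sigma\setminus\Gamma^*$ is an open square through the midpoint of an edge $e$, and we denote it by $e^*$. Let $q$ be the loop
\[
(0,0,0)\to(1,0,0)\to(1,1,0)\to(0,1,0)\to(0,0,0),
\]
with oriented edges $e_0,e_1,e_2,e_3$. Orient the remaining edges arbitrarily, and let $\tau_e$ be the unit tangent of $e$.

\begin{lemma}\label{lem:curl}
There is a smooth vector field whose time-one map $g$ has the following properties.
\begin{enumerate}
\item[(i)] $g$ fixes every edge other than $e_0$ pointwise, and $g(\Gamma)\cap\Gamma^*=\emptyset$.
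\item[(ii)] The curve $s\mapsto g(s,0,0)$, $s\in[0,1]$, meets $\Sigma$ exactly five times, all with $s\in[0.5,0.6]$. It crosses $e_0^*,e_1^*,e_2^*,e_3^*,e_0^*$, each time transversally and in the direction of the corresponding edge.
\item[(iii)] $g\circ q$ is homotopic in $\T^3\setminus\Gamma^*$ to $q$ traversed twice.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $\theta$ with $\theta(s)=0$ for $s\le0.55$ and $\theta(s)=2\pi$ for $s\ge0.6$, such that $\theta'>0$ in between and $\theta'\ge10$ wherever $\theta\in[\pi,3\pi/2]$. Set
\[
w(s):=\big(\tfrac14\sin\theta(s),\ \tfrac25(1-\cos\theta(s)),\ \tfrac14\sin\theta(s)\big).
\]
Let $\zeta$ be a cutoff equal to $1$ on $[0.3,0.85]\times[0,0.8]\times[-0.25,0.25]$ and supported in $(0.2,0.9)\times(-0.1,0.9)\times(-0.3,0.3)$. The latter box meets $\Gamma$ only in $e_0$. Let $g$ be the time-one map of $\zeta(x)w(x_1-x_3)$. This flow conserves $x_1-x_3$, so
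\[
y(s):=g(s,0,0)=(s,0,0)+w(s).
\]

We locate the intersections with $\Sigma$. We always have $y_1,y_2\in[0,1]$ and $|y_3|\le\frac14$. Next, $y_2=\frac12$ exactly when $\cos\theta=-\frac14$, which happens twice. The first time, $y_1>\frac12$ and $y_2'>0$. The second time, $y_1<\frac12$ and $y_2'<0$. These are the crossings of $e_1^*$ and $e_3^*$.

For $s\notin(0.55,0.6)$, the only solution of $y_1=\frac12$ is $s=\frac12$, a crossing of $e_0^*$. Now let $s\in(0.55,0.6)$. If $\theta\le\pi$, then $y_1>\frac12$, while $y_1<\frac12$ at $\theta=3\pi/2$. At a solution with $\theta\in[\pi,3\pi/2]$ we have $\sin\theta\in[-0.4,-0.2]$, hence $\cos\theta<-0.9$. There $y_2>\frac12$ and $y_1'=1+\frac14\theta'\cos\theta<0$. So this range contains exactly one solution, a crossing of $e_2^*$. For $\theta\ge3\pi/2$ we have $y_1'>0$ and $y_2<\frac12$, which gives exactly one more crossing of $e_0^*$. This proves (i) and (ii).

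Finally, $q$ and $g\circ q$ lie in $[0,1]^2\times[-\frac14,\frac14]$, which meets $\Gamma^*$ only in the segment $x_1=x_2=\frac12$. They wind around this segment once and twice, respectively. This proves (iii).
\end{proof}

\begin{proposition}\label{prop:doubling}
There are smooth vector fields $X,Y$ on $\T^3$ such that $e^X\circ e^Y$ doubles flux.
\end{proposition}

\begin{proof}
Let $v$ be a smooth, odd, $1$-periodic function that is negative on $(0,\frac12)$, satisfies $v'\ge-1$, and equals $-s$ near $s=0$ and $2s-1$ near $s=\frac12$. Let $\psi_t$ be the flow of $\dot s=v(s)$, and let $\Psi_t(x):=(\psi_t(x_1),\psi_t(x_2),\psi_t(x_3))$. For $T\ge0$ we have $\psi_{-T}'\le e^T$ everywhere. Moreover, for each $\beta>0$,
\begin{align}
\dist(\psi_T(s),\Z)+\psi_T'(s)&\le C_\beta e^{-T}&&\text{if }\dist(s,\tfrac12+\Z)\ge\beta,\label{eq:forward}\\
\psi_{-T}'(s)&\le C_\beta e^{-2T}&&\text{if }\dist(s,\Z)\ge\beta,\label{eq:backward}
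\end{align}
because these orbits reach a region where $v$ is linear in bounded time. We show that $f:=\Psi_T\circ g$ doubles flux for large $T$, where $g$ is given by Lemma~\ref{lem:curl}.

\medskip
\noindent\emph{Step 1: a neighborhood of the graph.}
For $\varepsilon\in(0,0.1)$, let $V$ be the set of points having at least two coordinates within distance $\varepsilon$ of $\Z$. Let $O$ be the set of points of $V$ having all coordinates within distance $0.1$ of $\Z$. In coordinates in which the edge $e$ is $[0,1]\times\{0\}^2$, define
\[
H_e:=[0.1,0.9]\times[-\varepsilon,\varepsilon]^2,\qquad H_e^+:=(-0.1,1.1)\times(-\varepsilon,\varepsilon)^2.
\]
We call the first of these coordinates \emph{axial}. The tubes $H_e$ are pairwise disjoint, and $V=O\cup H$ with $H:=\bigcup_eH_e$. The open box $H_e^+$ lies in $V$ and meets no tube other than $H_e$. For $\sigma\in(0,1]$, define the cones
\[
\cone_e:=\{\xi\in\R^3:|\xi-(\xi\cdot\tau_e)\tau_e|\le\sigma\,\xi\cdot\tau_e\}.
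\]

Call $p\in\Gamma$ a \emph{crossing from $e$ to $e'$} if $p\in e$ and $g(p)\in(e')^*$. By Lemma~\ref{lem:curl}, there are two crossings from $e_0$ to itself, one from $e_0$ to each of $e_1,e_2,e_3$, one from each $e\ne e_0$ to itself, and no others. At each of them $\tau_{e'}\cdot Dg(p)\tau_e>0$.

Choose short disjoint closed segments $I_p\subset e$ centered at the crossings, and let $N_p$ be the part of $H_e$ lying over $I_p$. If these segments, $\sigma$ and $\varepsilon$ are small enough, then $g(N_p)$ lies in the open unit cube centered at the midpoint of $e'$, and
\begin{equation}\label{eq:transverse}
\tau_{e'}\cdot Dg(x)\xi\ge c|\xi|\qquad\text{for }x\in N_p,\ \xi\in\cone_e.
\end{equation}
Let $V'$ be the closure of $V\setminus\bigcup_pN_p$, which contains $O$. After decreasing $\varepsilon$, we have $g(V')\cap\Sigma=\emptyset$. These choices are now fixed.

\medskip
\noindent\emph{Step 2: four open conditions.}
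We claim that, for large $T$, the map $h=f$ satisfies:
\begin{enumerate}
\item[(a)] If $h(x)\notin\inter V$, then $\|Dh(x)\|<\det Dh(x)$.
\item[(b)] $h(V')\subset\inter O$, and $\|Dh\|<1$ on $V'$.
\item[(c)] For each crossing $p$ from $e$ to $e'$, we have $h(N_p)\subset H^+_{e'}$. If $x\in N_p$ and $h(x)\in H_{e'}$, then $Dh(x)$ maps $\cone_e\setminus\{0\}$ into $\inter\cone_{e'}$.
\item[(d)] $h\circ q$ is homotopic in $\inter V$ to $q$ traversed twice.
\end{enumerate}
For (a), suppose $y=f(x)\notin\inter V$. Then at least two coordinates of $y$ are at distance at least $\varepsilon$ from $\Z$. By \eqref{eq:backward}, with constants independent of $T$,
\[
\frac{\|Df(x)\|}{\det Df(x)}\le C\max_{i\ne j}\psi_{-T}'(y_i)\psi_{-T}'(y_j)\le Ce^{-2T}e^T.
\]
Condition (b) and the inclusion in (c) follow from \eqref{eq:forward}. If $x\in N_p$ and $f(x)\in H_{e'}$, then the diagonal matrix $D\Psi_T(g(x))$ has axial entry at least $ce^{2T}$ by \eqref{eq:backward}. Its other two entries are at most $Ce^{-T}$ by \eqref{eq:forward}. Together with \eqref{eq:transverse}, this gives the rest of (c). For (d), the homotopy of Lemma~\ref{lem:curl}(iii) has compact image disjoint from $\Gamma^*$. So $\Psi_T$ maps it into $\inter V$ for large $T$, and $\Psi_T\circ q$ is a reparametrization of $q$.

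Fix such a $T$. By compactness, (a)--(d) hold for all $h$ in a $C^1$-neighborhood $\mathcal U$ of $f$. We may assume that $Dh$ and its inverse are uniformly bounded for $h\in\mathcal U$. Note that $h(V)\subset V$ and $h(O)\subset O$. From now on, $f_1,f_2,\ldots\in\mathcal U$ and $F_n:=f_n\circ\dots\circ f_1$.

\medskip
\noindent\emph{Step 3: the flux.}
Let $\rho$ be a smooth probability density supported in $[-\varepsilon,\varepsilon]^3$, and let $B_0(x):=\oint_q\rho(x-y)\,dy$, a vector-valued line integral. This field is smooth, divergence-free and mean-zero. Let
\[
a(x):=\big(\chi(x_1)\tilde\chi(x_2,x_3),0,0\big),
\]
where $\chi$ is supported in $(\frac14,\frac34)$ with integral $1$, and $\tilde\chi$ is supported in $(-\frac14,\frac14)^2$ and equals $1$ on $[-0.1,0.1]^2$. Then $a$ is curl-free near $V$, and $\oint_qa\cdot dy=1$.

By (d), each $f_j$ doubles the class of $q$ in $H_1(V)$. For $z\in\operatorname{supp}\rho$, the translate $q+z$ is homotopic to $q$ in $V$. Hence, by \eqref{eq:push},
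\[
\int a\cdot(F_n)_\#B_0=\int\rho(z)\oint_{F_n\circ(q+z)}a\cdot dy\,dz=2^n.
\]

\medskip
\noindent\emph{Step 4: stretching inside $V$.}
An \emph{arc} in $H_e$ is a $C^1$ graph over a compact, possibly degenerate, axial interval, contained in $H_e$ and with tangents in $\cone_e$. Its length is at most $2$.

Let $\ell$ be an arc in $H_e$ and let $h\in\mathcal U$. By (b), only the subarcs $\ell\cap N_p$ can have images meeting $H$. Let $p$ be a crossing from $e$ to $e'$, and consider the axial coordinate of $h(x)\in H^+_{e'}$ as $x$ runs along $\ell\cap N_p$. By (c), this function has positive derivative wherever its value lies in $[0.1,0.9]$. The preimage of $[0.1,0.9]$ is therefore an interval. So $h(\ell)\cap H$ consists of at most one arc for each crossing from $e$. By the list of crossings in Step 1, repeating this $m$ times produces at most $4\cdot2^m$ arcs.

Let $\Lambda_m:=\{x:F_j(x)\in H\text{ for }0\le j\le m\}$. Applying this count to the axial segments of $H_e$ and integrating over the cross-section gives
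\[
\int_{\Lambda_m\cap H_e}|DF_m\tau_e|\le C2^m.
\]
At a point of $\Lambda_m\cap H_e$, the matrix $L=DF_m$ maps $\cone_e$ into some $\cone_{e'}$. For $\xi\perp\tau_e$ with $|\xi|\le\sigma$, the two numbers $\tau_{e'}\cdot L(\tau_e\pm\xi)$ are nonnegative and sum to $2\tau_{e'}\cdot L\tau_e$. Thus $|L(\tau_e\pm\xi)|\le4|L\tau_e|$, and so $\|L\|\le C|L\tau_e|$. We obtain $\int_{\Lambda_m}\|DF_m\|\le C2^m$.

If $x\in V\setminus\Lambda_n$, let $m\le n$ be the first index with $F_m(x)\notin H$. From then on the orbit stays in $O$, so $\|DF_n(x)\|\le\|DF_m(x)\|$ by (b). If $m\ge1$, this is at most $C\|DF_{m-1}(x)\|$, and $x\in\Lambda_{m-1}$. Summing over $m$,
\begin{equation}\label{eq:inside}
\int_V\|DF_n\|\le C+C\sum_{m=0}^n2^m\le C2^n.
\end{equation}

\medskip
\noindent\emph{Step 5: stretching outside $V$.}
Partition $\T^3\setminus V$ into sets $A_0,\dots,A_n$, where $x\in A_m$ if $m$ is the last index up to $n$ with $F_m(x)\notin V$. Since $V$ is forward invariant, (a) gives $\|DF_m\|\le\det DF_m$ on $A_m$. In particular, $\int_{A_n}\|DF_n\|\le|\T^3|$.

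For $m<n$, we have $\|DF_{m+1}\|\le C\det DF_{m+1}$ on $A_m$, and $F_{m+1}(A_m)\subset V$. We change variables by $F_{m+1}$ and apply \eqref{eq:inside} to the remaining maps:
\[
\int_{A_m}\|DF_n\|\le C\int_V\|D(f_n\circ\dots\circ f_{m+2})\|\le C2^{n-m-1}.
\]
Summing over $m$ and adding \eqref{eq:inside} proves the second half of \eqref{eq:doubling}.
\end{proof}

The next lemma is a standard kind of controllability statement; compare~\cite{AC09}.

\begin{lemma}\label{lem:gradient}
For smooth vector fields $X,Y$ on $\T^3$, the map $e^X\circ e^Y$ is a $C^1$ limit of time-one maps of fields $\nabla\phi$, with $\phi$ a real trigonometric polynomial on $(\R/\Z)\times\T^3$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the $C^1$-closure of the group generated by the flows of smooth steady gradient fields. A finite composition of such flows is the time-one map of a smooth time-periodic gradient field, obtained by running them one after another with bump functions in time. Its potential can be approximated in $C^\infty$ by trigonometric polynomials. So it suffices to show that
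\[
\mathfrak g:=\{Z\in C^\infty(\T^3;\R^3):e^{tZ}\in\mathcal G\text{ for all }t\in\R\}
\]
contains every smooth field. Clearly $\mathfrak g$ is closed under scalar multiples and $C^\infty$ limits.

If $h_n=e^{Z/n}+O(n^{-3/2})$ in $C^1$, then the $n$-th iterate of $h_n$ converges to $e^Z$ in $C^1$. This follows from the discrete Gr\"onwall inequality, applied to a point together with its Jacobian matrix. Taking $h_n=e^{Z_1/n}\circ e^{Z_2/n}$, and then taking $h_n$ to be the commutator of $e^{Z_1/\sqrt n}$ and $e^{Z_2/\sqrt n}$, we see that $\mathfrak g$ is a Lie algebra.

Its complexification contains $Z_k:=ke^{ik\cdot x}$ for each $k\in\frac\pi2\Z^3$, and hence
\[
[Z_k,Z_{m-k}]=i\,\big(k\cdot(m-k)\big)\,(m-2k)\,e^{im\cdot x}.
\]
For fixed $m$, the factor $k\cdot(m-k)$ is nonzero whenever $|k|>|m|$, and the corresponding vectors $m-2k$ span $\C^3$. So $\mathfrak g$ contains all real trigonometric vector fields, and therefore all smooth ones.
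\end{proof}

We now show that a trace class operator cannot have very long transients.

\begin{lemma}\label{lem:Jensen}
Let $\sol$ be an operator on a complex Hilbert space with trace norm at most $K$, where $K\ge1$, and let $\eta\in(0,\frac12]$. There is $r\in[2e^{-\eta},2e^{-\eta/2}]$ such that, for every vector $b$ and all integers $0\le N<n$,
\[
r^{-N}\|\sol^Nb\|\le e^{128K^2/\eta}\big(\|b\|+r^{-n}\|\sol^nb\|\big).
\]
\end{lemma}

\begin{proof}
The Fredholm determinant $D(z):=\det(1-z\sol)$ is entire, $D(0)=1$, and $D(z)=0$ exactly when $1-z\sol$ is not invertible. We use the standard bounds~\cite[Chapters IV and V]{GK69}
\[
|D(z)|\le e^{K|z|},\qquad\|(1-z\sol)^{-1}\|\le e^{K|z|}/|D(z)|.
\]
Thus $h(z):=K|z|-\log|D(z)|$ is nonnegative, is subharmonic away from the zeros $z_j$ of $D$, and bounds $\log\|(1-z\sol)^{-1}\|$ from above. By Jensen's formula,
\[
\int_0^1\log|D(se^{2\pi i\varphi})|\,d\varphi=\sum_{|z_j|<s}\log\frac s{|z_j|}\ge0.
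\]
So $h$ has mean at most $K$ on each circle $|z|=s\le1$. Taking $s=e$ also shows that $D$ has at most $eK$ zeros in the closed unit disc.

The interval $[\frac12e^{\eta/2},\frac12e^\eta]\subset[\frac12,1]$ has length at least $\eta/4$. The numbers $|z_j|$ cut it into at most $4K$ pieces. Hence it contains an interval $(s-w,s+w)$, with $w=\eta/(32K)$, that contains no $|z_j|$. For $|z|=s$, the sub-mean value inequality on the disc of radius $w$ about $z$ gives
\[
h(z)\le\frac1{\pi w^2}\int_{s-w<|z'|<s+w}h(z')\,d^2z'\le\frac{4K}w=\frac{128K^2}\eta.
\]

Set $r:=1/s$ and $M:=e^{128K^2/\eta}$. Let $\Pi$ be the Riesz projection of $\sol$ for the eigenvalues of modulus greater than $r$. The operator $\sol$ is invertible on the range of $\Pi$, and on $|z|=s$ we have
\[
(1-z\sol)^{-1}=\sum_{k\ge0}z^k\sol^k(1-\Pi)-\sum_{k\ge1}z^{-k}\sol^{-k}\Pi.
\]
Cauchy's estimates give $\|\sol^k(1-\Pi)\|\le Mr^k$ for $k\ge0$ and $\|\sol^{-k}\Pi\|\le Mr^{-k}$ for $k\ge1$. The lemma now follows from
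\[
\sol^Nb=\sol^N(1-\Pi)b+\sol^{-(n-N)}\Pi\,\sol^nb.\qedhere
\]
\end{proof}

It is convenient to drop the divergence constraint and consider, for arbitrary vector fields,
\begin{equation}\label{eq:extended}
\partial_tB+u\cdot\nabla B-B\cdot\nabla u+(\nabla\cdot u)B=\kappa\Delta B.
\end{equation}
The divergence $\varrho=\nabla\cdot B$ then solves
\begin{equation}\label{eq:FP}
\partial_t\varrho+\nabla\cdot(u\varrho)=\kappa\Delta\varrho.
\end{equation}
So divergence-free data stay divergence-free, and for such data \eqref{eq:extended} is \eqref{eq:induction}. From now on, $u$ is smooth and has period $1$ in time, and $\sol$ is the solution operator of \eqref{eq:extended} from time $0$ to time $1$.

\begin{lemma}\label{lem:smoothing}
Let $\kappa\in(0,1]$, and let $S$ be the solution operator of \eqref{eq:extended} or \eqref{eq:FP} over a time interval of length between $\frac14$ and $1$. Then
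\[
\|S\|_{L^2\to L^\infty}+\|S\|_{L^1\to L^2}\le C\kappa^{-1},
\]
and the trace norm of $S$ on $L^2$ is at most $C\kappa^{-2}$.
\end{lemma}

\begin{proof}
Both equations, and their time-reversed adjoints, have the form $\partial_tw+b\cdot\nabla w+Aw=\kappa\Delta w$, with $b,A$ smooth and independent of $\kappa$. The usual energy estimate is
\[
\frac d{dt}\|w\|_{H^m}^2+\kappa\|w\|_{H^{m+1}}^2\le C_m\|w\|_{H^m}^2.
\]
It gains one derivative, at cost $C\kappa^{-1/2}$, on any time interval of fixed length. So $S$ and $S^*$ map $L^2$ to $H^m$ with norm at most $C_m\kappa^{-m/2}$. The first claim follows from $H^2\subset L^\infty$ and duality. The second follows from the case $m=4$, since $(1-\Delta)^{-2}$ is trace class on $\T^3$.
\end{proof}

\begin{proposition}\label{prop:long time}
Suppose that the time-one map of $u$ doubles flux, with seed field $B_0$. There is $c_1>0$ such that, for all sufficiently small $\kappa$ and with $\delta:=e^{-c_1/\kappa}$,
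\begin{align}
\|\sol^nB_0\|_{L^2}&\ge c\,2^n&&\text{for }0\le n\le\delta^{-1/2},\label{eq:long lower}\\
\|\sol^n\|_{L^2\to L^2}&\le C\kappa^{-2}\,2^n(1+C\delta)^n&&\text{for all }n\ge0.\label{eq:long upper}
\end{align}
\end{proposition}

\begin{proof}
Let $W$ be a Brownian motion in $\R^3$, and let $\Phi_{s,t}$ be the flow of $dX_t=u(t,X_t)\,dt+\sqrt{2\kappa}\,dW_t$. The noise is additive, so $\partial_tD\Phi_{s,t}=Du(t,\Phi_{s,t})D\Phi_{s,t}$. Hence $D\Phi_{s,t}$ and its inverse obey deterministic bounds for $t-s\le1$.

We use the classical representation~\cite{MRS85}
\begin{equation}\label{eq:representation}
\sol B=\E\,(\Phi_{0,1})_\#B.
\end{equation}
To verify it, let $\alpha$ solve the backward adjoint equation $\partial_t\alpha+u\cdot\nabla\alpha+(Du)^{\mathsf T}\alpha+\kappa\Delta\alpha=0$ with smooth data at time $1$. By It\^o's formula, $\alpha(t,\Phi_{0,t}(x))\cdot D\Phi_{0,t}(x)B(x)$ is a martingale. Integrating in $x$ and using \eqref{eq:push} gives $\E\int\alpha_1\cdot(\Phi_{0,1})_\#B=\int\alpha_0\cdot B=\int\alpha_1\cdot\sol B$.

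The map $\Phi_{0,t}-\sqrt{2\kappa}W_t$ is the flow of the field $u(t,\cdot+\sqrt{2\kappa}W_t)$. So there is $\beta>0$, independent of $\kappa$, such that $\Phi_{0,1}\in\mathcal U$ on the event $E_1\cap E_2$, where
\[
E_1:=\Big\{\sup_{0\le t\le1/2}\sqrt{2\kappa}|W_t|\le\beta\Big\},\qquad
E_2:=\Big\{\sup_{1/2\le t\le1}\sqrt{2\kappa}|W_t-W_{1/2}|\le\beta\Big\}.
\]
These events are independent, and each fails with probability at most $Ce^{-c/\kappa}$. Split $\sol=G+R$, where $GB:=\E[\mathbf 1_{E_1\cap E_2}(\Phi_{0,1})_\#B]$. Different periods are independent and identically distributed. So \eqref{eq:push} and \eqref{eq:doubling} give, for all $n\ge0$,
\begin{equation}\label{eq:good}
\int a\cdot G^nB_0=2^n\,\mathbb P(E_1\cap E_2)^n,\qquad\|G^n\|_{L^\infty\to L^1}\le C_02^n.
\end{equation}

We next bound $R$ from $L^1$ to $L^\infty$. Let $P_1,P_2$ be the solution operators of \eqref{eq:FP} on the two halves of the period. Each $P_i$ is the expected push-forward of densities by the stochastic flow on that half. Let $\tilde P_i$ be the same expectation restricted to the complement of $E_i$. The bound on $D\Phi_{0,1}$ and independence give the pointwise estimate
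\[
|RB|\le C\big(P_2\tilde P_1+\tilde P_2P_1\big)|B|.
\]
Each $\tilde P_i$ has norm at most $Ce^{-c/\kappa}$ on both $L^1$ and $L^\infty$. By Lemma~\ref{lem:smoothing}, applied on two quarter periods, $\|P_i\|_{L^1\to L^\infty}\le C\kappa^{-2}$. Thus, for a suitable $c_1>0$ and all small $\kappa$,
\[
\|R\|_{L^1\to L^\infty}\le\delta,\qquad\mathbb P(E_1\cap E_2)\ge1-\delta.
\]

Now expand $(G+R)^n$. There are $\binom nk$ terms of the form $G^{n_0}RG^{n_1}R\cdots RG^{n_k}$, where $n_0+\dots+n_k=n-k$. Therefore
\begin{equation}\label{eq:expansion}
\|\sol^n-G^n\|_{L^\infty\to L^1}\le\sum_{k=1}^n\binom nkC_0^{k+1}2^{n-k}\delta^k\le C_02^n\big((1+C_0\delta)^n-1\big).
\end{equation}
For $n\le\delta^{-1/2}$, \eqref{eq:good} and \eqref{eq:expansion} give $\int a\cdot\sol^nB_0\ge2^n(1-C\delta^{1/2})$, which implies \eqref{eq:long lower}. For all $n$, they give $\|\sol^n\|_{L^\infty\to L^1}\le C_02^n(1+C_0\delta)^n$. Applying Lemma~\ref{lem:smoothing} in the first and last periods yields \eqref{eq:long upper}.
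\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Doubling flux is an open property. So by Proposition~\ref{prop:doubling} and Lemma~\ref{lem:gradient}, there is a real trigonometric polynomial $\phi$ such that the time-one map of $\nabla\phi$ doubles flux. The same then holds, with the same $B_0$, for every smooth $u$ of period $1$ that is close enough to $\nabla\phi$ in $C^0_tC^1_x$. Fix such a $u$, and let $\delta$ be as in Proposition~\ref{prop:long time}.

We apply Lemma~\ref{lem:Jensen} to $\sol$ on $L^2(\T^3;\C^3)$, with
\[
b=B_0,\qquad K=C\kappa^{-2},\qquad\eta=\delta^{1/8},\qquad N=\lfloor\delta^{-1/2}\rfloor.
\]
This $K$ is admissible by Lemma~\ref{lem:smoothing}. Since $r\le2e^{-\eta/2}$, \eqref{eq:long lower} gives $r^{-N}\|\sol^NB_0\|_{L^2}\ge ce^{N\eta/2}$. Hence, for every $n>N$,
\[
r^{-n}\|\sol^nB_0\|_{L^2}\ge c\exp\Big(\tfrac14\delta^{-3/8}-C\kappa^{-4}\delta^{-1/8}\Big)-\|B_0\|_{L^2}.
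\]
The right side exceeds $1$ for small $\kappa$, because $\delta=e^{-c_1/\kappa}$. Using $r\ge2e^{-\eta}$ for $n>N$, and \eqref{eq:long lower} for $n\le N$, we obtain
\[
\|B^\kappa_n\|_{L^2}\ge c\,2^ne^{-\eta n}\qquad\text{for all }n\ge0.
\]

The $L^2$ energy estimate gives $\|B^\kappa_{t'}\|_{L^2}\le C\|B^\kappa_t\|_{L^2}$ for $t\le t'\le t+1$, uniformly in $\kappa$. Taking $t'=\lceil t\rceil$ proves \eqref{eq:main lower}. The same estimate and \eqref{eq:long upper} give $\gamma(u,\kappa)\le\log2+C\delta$. After decreasing $c$ and $\kappa_0$, this proves \eqref{eq:main rate}.
\end{proof}

\section{Discussion of AI use}

The argument and the text of this paper were produced by an AI system. They have not been checked by a human or by a proof assistant.

\end{document}
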